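# Uniform expansion for the affine actions of $SL_m(\mathbb Z/q\mathbb Z)$ and logarithmic diameter bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix integers $m,r\ge 2$. Let $q$ be any modulus, $S$ any generating set of $SL_m(\mathbb Z/q\mathbb Z)$ with at most $r$ elements, and $v$ any unimodular vector. We prove that the graph on $(\mathbb Z/q\mathbb Z)^m$ with edges $x\sim sx$ $(s\in S)$ and $x\sim x+v$ is an expander, with a constant depending only on $m$ and $r$. No modulus and no generating set is excluded.

This follows from a relative property (T) that is uniform in the generators and holds in every non-trivial irreducible representation. There are two consequences for Cayley graphs. Adding two arbitrary opposite root elements to $S$ gives a uniform expander on $SL_{m+1}(\mathbb Z/q\mathbb Z)$. For a fixed prime $p\nmid 2m$, every generating set of $SL_m(\mathbb Z/p^n\mathbb Z)$ gives logarithmic diameter once an arbitrary element is added at each dyadic congruence level.

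## 1. Introduction

For a finite group $G$ with generating set $S$, let $\operatorname{diam}(G,S)$ be the diameter of the Cayley graph. Refining work of Gamburd and Shahshahani [GS], Dinai [Di] proved that for a fixed prime $p>m$ the groups
$$G_n=SL_m(\mathbb Z/p^n\mathbb Z)$$
have diameter $O(\log^{d}|G_n|)$ for every $d>4$ and *every* generating set. The proof descends the congruence filtration by the Solovay–Kitaev method. That method has since been sharpened (see [Bra], and [Ku] for Lie groups), but it has not reached the exponent $1$. One expects the following.

**Conjecture 1.1.** For fixed $m$ and $r$, the Cayley graphs of $SL_m(\mathbb Z/q\mathbb Z)$, over all $q$ and all generating sets with at most $r$ elements, form a family of expanders. In particular their diameters are $O(\log q)$.

The question of such uniformity goes back to Lubotzky and Weiss [LW]. For prime $q$ the statement is part of a conjecture of Breuillard (see [BB]). Expansion is known for the reductions of a fixed set of integer matrices generating a Zariski dense subgroup [BV], with a constant depending on that set. Breuillard and Gamburd [BG] for $m=2$, and Becker and Breuillard [BB] in general, proved the conjecture for the primes outside a possible exceptional set of density zero. Their method cannot rule out exceptional primes, and it does not treat the powers of a fixed prime.

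We do not prove Conjecture 1.1. We prove its *relative* version, for abelian normal subgroups, and here there are no exceptions at all. A vector is *unimodular* if its coordinates generate the unit ideal.

**Theorem 1.2.** *For all $m,r\ge2$ there is $c>0$ with the following property. Let $q\ge2$, let $S$ be a generating set of $SL_m(\mathbb Z/q\mathbb Z)$ with $|S|\le r$, and let $v\in(\mathbb Z/q\mathbb Z)^m$ be unimodular. In the graph on $(\mathbb Z/q\mathbb Z)^m$ with edges*
$$x\sim sx\quad(s\in S),\qquad x\sim x+v,$$
*every set $Y$ containing at most half of the vertices has at least $c|Y|$ neighbours outside $Y$. In particular the diameter is $O_{m,r}(\log q)$.*

For elementary generators these are essentially the expanders of Margulis [Ma] and Gabber–Galil [GG]. Burger [Bu] treated other fixed integer matrices. For prime $q$, Lindenstrauss and Varjú [LV] bounded the spectral gap of an affine action in terms of the gap of its linear part. Through their theorem, Theorem 1.2 for primes would follow from Conjecture 1.1. The results of [BB] on perfect groups cover almost all primes. As far as we know, Theorem 1.2 is new for $m=2$ and $q$ prime, and also for the powers of a single prime.

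The next theorem proves Conjecture 1.1 for a large family of generating sets. A set $T$ has *Kazhdan constant at least $\kappa$* if every unitary representation with a unit vector moved by less than $\kappa$ by each $t\in T$ has a non-zero fixed vector. For finite groups this implies expansion.

**Theorem 1.3.** *For all $m,r\ge2$ there is $\kappa>0$ with the following property. Let $q\ge0$, let $S$ generate $SL_m(\mathbb Z/q\mathbb Z)$ with $|S|\le r$, and let $v,w$ be unimodular. Then the matrices*
$$\begin{pmatrix}s&0\\0&1\end{pmatrix}\ (s\in S),\qquad \begin{pmatrix}I&v\\0&1\end{pmatrix},\qquad \begin{pmatrix}I&0\\w^{T}&1\end{pmatrix}$$
*have Kazhdan constant at least $\kappa$ in $SL_{m+1}(\mathbb Z/q\mathbb Z)$. The case $q=0$ is the group $SL_{m+1}(\mathbb Z)$.*

For the groups $G_n$, we show that each dyadic block of the congruence filtration can be crossed at optimal cost, given one element of that block. Only $\lceil\log_2n\rceil$ elements are needed, and they may be arbitrary.

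**Theorem 1.4.** *Let $p\nmid 2m$ be a prime and let $S$ be any generating set of $G_n$. For each $i\ge0$ with $2^i<n$, let $u_i\in G_n$ be any element that is trivial modulo $p^{2^i}$ but not modulo $p^{2^i+1}$. Put $T=S\cup\{u_0,u_1,\dots\}$. Then*
$$\operatorname{diam}(G_n,T)\le \operatorname{diam}(G_1,S)+C\log|G_n|,$$
*where $C$ can be chosen to depend only on $m$ and $|S|$, or only on $m$ and $p$. Moreover, the smallest non-zero eigenvalue of the Laplacian $\sum_{t\in T}(2-t-t^{-1})$ is at least a positive constant depending only on $m$ and $p$.*

The classical arguments [GG, Bu, Sh] show that most generators push a small non-zero character away from zero. What "small" means there depends on the size of the matrix entries, over which we have no control. We replace distance from zero by a function defined through identities among generic matrices, which hold for all generating sets at once.

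One of these identities supplies a multiplier that is small on all unitary representations. In this role it is modelled on the proofs of the height gap theorem by Breuillard [Bre] and by Chen, Hurtado and Lee [CHL]. We construct it from the Frobenius congruence, as Dobrowolski [Do] did for Lehmer's problem. Theorem 1.3 is deduced by Shalom's bounded generation argument [Sh].

## 2. Preliminaries

Fix $m,r\ge2$ and a representation $\rho:SL_m\to GL_d$ defined over $\mathbb Z$, with $d\ge2$, that is irreducible over $\mathbb C$. The applications use the standard representation, its dual, and the adjoint representation. The word "bounded" and the $O$-notation refer to constants depending only on $m$, $r$ and $\rho$.

For $q\ge0$, the group $SL_m(\mathbb Z/q\mathbb Z)$ acts through $\rho$ on $M=(\mathbb Z/q\mathbb Z)^d$. For $v\in M$, let $M_v$ be the smallest invariant subgroup containing $v$.

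A *character* of an abelian group is a homomorphism to $\mathbb R/\mathbb Z$. We write $\|\theta\|$ for the distance from $\theta\in\mathbb R/\mathbb Z$ to $0$. For a character $\chi$ and a finite set $X$, put
$$\|\chi\|_X=\max_{x\in X}\|\chi(x)\|.$$

**Definition 2.1.** Let $U$ be the ring of regular functions on $SL_m\times SL_m$ over $\mathbb Z$. It is an integrally closed domain, and its fraction field $K$ has transcendence degree less than $2m^2$. The two coordinate matrices define a homomorphism from the free group $F=\langle x_1,x_2\rangle$ to $SL_m(U)$. We compose it with $\rho$ and identify each word with the resulting matrix in $M_d(U)$.

A pair $y\in SL_m(\mathbb Z/q\mathbb Z)^2$ gives evaluation maps $U\to\mathbb Z/q\mathbb Z$ and $M_d(U)\to M_d(\mathbb Z/q\mathbb Z)$, both written $a\mapsto a(y)$.

Let $K_0\subset K$ be the field generated by the traces of the words. Let $R$ be the $\mathbb Z$-span of the words, and $D$ their $K_0$-span.

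The image of $F$ is Zariski dense in $SL_m(\overline K)$. Indeed, this holds for some specialization to a pair of integer matrices, and linear independence is inherited from a specialization. By Burnside's theorem we can choose a basis $E$ of $M_d(K)$ consisting of words and containing $1$. Since the trace form is non-degenerate, $E$ is also a $K_0$-basis of $D$. Hence $LD\cong L\otimes_{K_0}D$ for every field $K_0\subset L\subset\overline K$.

We use Posner's theorem [Ro, §1.7]: if a prime ring satisfies a polynomial identity and has centre $Z$, then inverting the non-zero elements of $Z$ gives a finite-dimensional central simple algebra over $\operatorname{Frac}Z$. The ring $R$ spans $M_d(K)$, so it is prime and its centre consists of scalars. The resulting algebra has degree $d$, so the traces of its elements lie in $\operatorname{Frac}Z$. It therefore contains $D$, and we obtain:
$$\text{for every finite }X\subset D\text{ there is a non-zero }z\in U\text{ with }zX\subset R.\tag{2.1}$$

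Now fix a list of words $c_1,\dots,c_A$ with the following properties.

* (a) $c_{A+1-a}=c_a^{-1}$ for all $a$.
* (b) The traces of the $c_a$ generate $K_0$. This is possible because a subfield of a finitely generated field is finitely generated.
* (c) The list contains the words $x_1^jx_2$ for $j\in J$, where $J$ is a set of $2m^2$ odd primes any two of which differ by more than $4$.

**Definition 2.2.** Let $\Lambda\subset\overline K$ be the ring generated by the eigenvalues of $c_1,\dots,c_A$, and let $L$ be its fraction field. By (b) and Newton's identities, $L$ is a finite Galois extension of $K_0$. Let $\operatorname{Tr}:L\to K_0$ be the trace, and put $\Lambda_0=\Lambda\cap K_0$.

For a vector $\mathbf t=(t_1,\dots,t_A)$ of non-negative integers, let $\Sigma(\mathbf t)$ be the set of products $\beta_1\cdots\beta_A$ in which $\beta_a$ is a product of at most $t_a$ eigenvalues of $c_a$, repetitions allowed. Put
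$$B(\mathbf t)=\{\operatorname{Tr}(\beta)\,e:\ \beta\in\Sigma(\mathbf t),\ e\in E\}.$$
An integer in place of $\mathbf t$ denotes a constant vector, and $\mathbf e_a$ is the $a$-th unit vector.

The Galois group permutes the eigenvalues of each $c_a$, so traces and norms of elements of $\Lambda$ lie in $\Lambda_0$. Eigenvalues are integral over $U$, so $\Lambda_0\subset U$. Thus $B(\mathbf t)$ is a finite subset of $D\cap M_d(U)$. Note also that $\Sigma(\mathbf t)\Sigma(\mathbf t')=\Sigma(\mathbf t+\mathbf t')$.

## 3. Statement of the main results

The first lemma is an algebraic form of ping-pong. Any $d$ of the translates $g_{a,i}B(\cdot)$ control a set that is larger by $N$ in one direction and smaller by a constant in the others. It is essential that the losses do not depend on $N$.

**Lemma 3.1.** *Put $k=4Ad$. There exist words $h_1,\dots,h_k$, a non-zero $\Delta\in\Lambda_0$, and integers $\tau_0,C_0\ge1$ with the following property. Let $1\le a\le A$ and $N\ge1$, and put $g_{a,i}=h_ic_a^Nh_i^{-1}$. Suppose that all coordinates of $\mathbf t$ are at least $2dN$, and that $I\subset\{1,\dots,k\}$ has $d$ elements. Then every element of $\Delta B(\mathbf t+N\mathbf e_a)$ is a sum of at most $C_0$ elements of*
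$$\pm\bigcup_{i\in I}g_{a,i}\,B(\mathbf t+\tau_0).$$

The second lemma compensates for the factor $C_0$.

**Lemma 3.2.** *For every $\varepsilon>0$ there are a non-zero $P_0\in\Lambda_0$ and an integer $\tau_1$ such that $P_0$ is both*

1. *an integer combination of elements of $\Sigma(\tau_1)$, and*
2. *a rational combination of elements of $\Sigma(\tau_1)$ whose coefficients have absolute values of total at most $\varepsilon$.*

Together the two lemmas give the iteration step.

**Proposition 3.3.** *There exist a finite set $B\subset R$ containing a non-zero scalar matrix $z\cdot1$, a non-zero $P\in U$, a finitely supported symmetric probability measure $\omega$ on $F$, and $\eta_0>0$ with the following property. For every character $\chi$ of $M_d(U)$ and every $0<\delta\le\eta_0$,*
$$\|\chi\|_{PB}>\delta/2\quad\Longrightarrow\quad\omega\{g:\|\chi\|_{gB}>\delta\}\ge3/4 .$$

Our main theorem concerns measures on the compact group $\widehat M$ of characters of $M$. Distances between measures are in total variation.

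**Theorem 3.4.** *Let $q\ge0$, let $S$ generate $SL_m(\mathbb Z/q\mathbb Z)$ with $|S|\le r$, and let $v\in M$. Let $\nu$ be a Borel probability measure on $\widehat M$. Suppose that each map $\xi\mapsto\xi\circ s$, for $s\in S$, moves $\nu$ by at most $\varepsilon$, and that $\int\|\xi(v)\|\,d\nu\le\varepsilon$. Then*
$$\nu\{\xi:\ \xi\text{ is non-trivial on }M_v\}=O(\varepsilon).$$

In terms of representations this is a uniform relative property (T). It applies to non-split extensions as well as split ones.

**Theorem 3.5.** *There is a bounded $C$ with the following property. Let $H$ be a group containing $M$. Let $S\subset H$ consist of at most $r$ elements that normalize $M$ and act on it as the elements of a generating set of $SL_m(\mathbb Z/q\mathbb Z)$. Then for every $v\in M$, every unitary representation $\pi$ of $H$ and every vector $\psi$,*
$$\operatorname{dist}\bigl(\psi,\operatorname{Fix}(M_v)\bigr)\le C\max_{t\in S\cup\{v\}}\|\pi(t)\psi-\psi\|.$$

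## 4. Proofs

***Proof of Lemma 3.1:*** Let $\lambda$ be an eigenvalue of $c_a$. Divide the minimal polynomial of $c_a$ by $X-\lambda$ and evaluate the quotient at $c_a$. This gives $\Pi=\Pi_{a,\lambda}\in LD$ with
$$\Pi\ne0,\qquad c_a\Pi=\lambda\Pi .$$
Let $W_{a,\lambda}\subset\overline K^{\,d}$ be the image of $\Pi$.

Choose $h_1,\dots,h_k$ in turn so that, for each $W=W_{a,\lambda}$, the space $h_iW$ lies in no proper subspace that is a sum of some of $h_1W,\dots,h_{i-1}W$. Since $\rho$ is irreducible, each of these finitely many conditions excludes a proper closed subset of $SL_m$. The choice is therefore possible by Zariski density. Any $d$ of the spaces $h_iW$ then span $\overline K^{\,d}$.

Consequently, for $|I|=d$, the equation
$$\sum_{i\in I}h_i\Pi\,Y_i=1$$
has a solution with $Y_i\in M_d(\overline K)$. In the basis $E$ this is a linear system over $L$, so it has a solution with $Y_i\in LD$. We have $g_{a,i}h_i\Pi=\lambda^Nh_i\Pi$. Expanding $h_i\Pi Y_ie$ in the basis $E$, we get for every $e\in E$
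$$\lambda^Ne=\sum_{i\in I}\sum_{e'\in E}\alpha_{i,e,e'}\;g_{a,i}\,e',\qquad\alpha_{i,e,e'}\in L.\tag{4.1}$$

As $a,\lambda,I$ vary, only finitely many coefficients occur, and they do not depend on $N$. Let $\Delta\in\Lambda_0$ be the norm of a common denominator for them in $\Lambda$. Choose $\tau_0$ and $C_0$ so that each $\Delta\alpha_{i,e,e'}$ is a sum of at most $C_0/d^3$ elements of $\pm\Sigma(\tau_0)$.

We claim that
$$\Sigma(\mathbf t+N\mathbf e_a)\subset\bigcup_\lambda\lambda^N\,\Sigma(\mathbf t),\tag{4.2}$$
where $\lambda$ runs over the eigenvalues of $c_a$. Consider a product of $j\le t_a+N$ such eigenvalues. If $j\ge dN$, one of them occurs at least $N$ times and can be factored out. If $j<dN$, multiply by $(\det c_a)^N=1$. The new product has fewer than $2dN\le t_a$ factors, and some eigenvalue occurs in it at least $N$ times. This proves (4.2).

By (4.2), an element of $\Delta B(\mathbf t+N\mathbf e_a)$ has the form $\Delta\operatorname{Tr}(\lambda^N\beta)e$ with $\beta\in\Sigma(\mathbf t)$. Multiply (4.1) by $\Delta\beta$ and apply $\operatorname{Tr}\otimes1$ on $LD=L\otimes_{K_0}D$. Since $\Delta\in K_0$ and $g_{a,i}e'\in D$, we obtain
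$$\Delta\operatorname{Tr}(\lambda^N\beta)\,e=\sum_{i\in I}\sum_{e'\in E}g_{a,i}\operatorname{Tr}(\beta\,\Delta\alpha_{i,e,e'})\,e' .$$
The right side is a sum of the required form. $\square$

***Proof of Lemma 3.2:*** We first find many multiplicatively independent eigenvalues. Let $\sigma:U\to\mathbb Z$ be evaluation at the pair of elementary matrices $(e_{12}(1),e_{21}(1))$. By integrality, $\sigma$ extends to a ring homomorphism $U[\Lambda]\to\mathbb C$.

The matrix $e_{12}(j)e_{21}(1)\in SL_2(\mathbb Z)$ has eigenvalues $\epsilon_j^{\pm1}$, where $\epsilon_j>1$ is a unit of $\mathbb Q(\sqrt{j(j+4)})$. The restriction of $\rho$ to this copy of $SL_2$ is non-trivial, so it has a positive weight $w$. For $j\in J$ we can therefore choose an eigenvalue $\mu_j\in\Lambda$ of $x_1^jx_2$ with $\sigma(\mu_j)=\epsilon_j^{\,w}$.

The numbers $\epsilon_j$, $j\in J$, are multiplicatively independent. Indeed, every non-zero power of $\epsilon_j$ generates $\mathbb Q(\sqrt{j(j+4)})$. The prime $j$ ramifies in this field, but not in the compositum of the fields belonging to smaller elements of $J$.

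Since $|J|$ exceeds the transcendence degree of $K$, there is a non-zero integer polynomial $f$ with $f(\mu)=0$, where $\mu=(\mu_j)_{j\in J}$. For a prime $\ell$, write $\mu^\ell=(\mu_j^\ell)_{j\in J}$. Then
$$f(\mu^\ell)\equiv f(\mu)^\ell=0\pmod{\ell\Lambda},$$
so $P_1=f(\mu^\ell)/\ell$ belongs to $\Lambda$.

The monomials of $f$ take distinct positive real values at $\sigma(\mu)$. For large $\ell$ the largest of them dominates in $\sigma(f(\mu^\ell))$, so $P_1\ne0$.

By its definition, $P_1$ is a rational combination of products of eigenvalues whose coefficients have absolute values of total at most $\|f\|_1/\ell$. The same holds for each Galois conjugate of $P_1$. Take $\ell$ so large that $\|f\|_1/\ell\le\min(1,\varepsilon)$, and let $P_0$ be the norm of $P_1$ from $L$ to $K_0$. Both assertions hold once $\tau_1$ is large enough. $\square$

***Proof of Proposition 3.3:*** Take $h_i,\Delta,\tau_0,C_0$ from Lemma 3.1. Apply Lemma 3.2 with $\varepsilon=\frac12C_0^{-A}$ to get $P_0$ and $\tau_1$. Put
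$$N=A\tau_0+\tau_1,\qquad \tau=A\tau_0+2dN,\qquad P=P_0\Delta^A .$$
For $0\le a\le A$ define
$$X_a=\Delta^a\,B\bigl(\tau-a\tau_0+N(\mathbf e_1+\dots+\mathbf e_a)\bigr).$$
Thus $X_0=B(\tau)$ and $X_A=\Delta^AB(\tau+\tau_1)$.

Let $\omega$ be the law of
$$g=g_{A,i_A}\cdots g_{2,i_2}\,g_{1,i_1},$$
where the indices are independent and uniform in $\{1,\dots,k\}$. It is symmetric by (a).

By Lemma 3.1, for every character $\chi$ and every set $I$ of $d$ indices,
$$\|\chi\|_{X_a}\le C_0\max_{i\in I}\|\chi\|_{g_{a,i}X_{a-1}} .$$
Hence all but at most $d-1$ indices $i$ satisfy $\|\chi\|_{g_{a,i}X_{a-1}}\ge C_0^{-1}\|\chi\|_{X_a}$. Apply this to $\chi$ with $a=A$, then to the character $x\mapsto\chi(g_{A,i_A}x)$ with $a=A-1$, and so on. With probability at least $1-Ad/k=3/4$ we get
$$\|\chi\|_{gX_0}\ge C_0^{-A}\|\chi\|_{X_A}.\tag{4.3}$$

Next we show that there is $\eta_1>0$ such that
$$\|\chi\|_{X_A}\le\eta_1\quad\Longrightarrow\quad\|\chi\|_{PX_0}\le\tfrac12C_0^{-A}\,\|\chi\|_{X_A}.\tag{4.4}$$
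An element of $PX_0$ has the form $u=\Delta^A\operatorname{Tr}(P_0\beta)e$ with $\beta\in\Sigma(\tau)$. By Lemma 3.2 it has two expressions
$$u=\sum_{x\in X_A}n_x\,x=\sum_{x\in X_A}\alpha_x\,x,\qquad n_x\in\mathbb Z,\quad\alpha_x\in\mathbb Q,\quad\sum_x|\alpha_x|\le\tfrac12C_0^{-A}.$$
Let $b$ be a common denominator of the $\alpha_x$, and let $\tilde\chi(x)\in(-\frac12,\frac12]$ represent $\chi(x)$. The integer relation $\sum b(n_x-\alpha_x)x=0$ shows that the real number $\sum b(n_x-\alpha_x)\tilde\chi(x)$ is an integer. If $\eta_1$ is small enough, this integer is $0$. Then $\chi(u)$ is represented by
$$\sum n_x\tilde\chi(x)=\sum\alpha_x\tilde\chi(x).$$
Since $PX_0$ is finite, this proves (4.4).

Put $\eta_0=C_0^{-A}\eta_1$. Suppose that $\delta\le\eta_0$ and $\|\chi\|_{PX_0}>\delta/2$. Then (4.4) forces $\|\chi\|_{X_A}>C_0^A\delta$. By (4.3), $\|\chi\|_{gX_0}>\delta$ with probability at least $3/4$.

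Finally, use (2.1) to choose a non-zero $z_0\in U$ with $B:=z_0X_0\subset R$. Applying what we have proved to the character $x\mapsto\chi(z_0x)$ gives the required implication. The set $B$ contains the non-zero scalar matrix $z_0\operatorname{Tr}(1)\cdot1$. $\square$

***Proof of Theorem 3.4:*** Take $B,z,P,\omega,\eta_0$ from Proposition 3.3, and put $Q=Pz\in U$. As $SL_m(\mathbb Z)$ is Zariski dense, there is $y_0\in SL_m(\mathbb Z)^2$ with $Q_0:=Q(y_0)\ne0$. Put
$$\eta=\min\bigl(\eta_0,\ 1/(2|Q_0|)\bigr).$$
These choices depend only on $m$ and $\rho$. List $S$ as an $r$-tuple, with repetitions if necessary. Every word $w$ of bounded length in $S$ moves $\nu$ by $O(\varepsilon)$ and satisfies
$$\int\|\xi(wv)\|\,d\nu=O(\varepsilon).\tag{4.5}$$

*Step 1: choosing pairs.* Let $U_r$ be the Noetherian ring of regular functions on $SL_m^{\,r}$ over $\mathbb Z$. Consider the ideal of $U_r$ generated by the functions $Q(w_1,w_2)$, where $w_1,w_2$ run over all words in $r$ letters. It is generated by finitely many of them. Evaluate these finitely many pairs of words at $S$, and call the resulting set $\mathcal Y_0$.

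The reduction of $y_0$ modulo $q$ is a pair of words in $S$, because $S$ generates. Therefore
$$Q_0\ \text{ lies in the ideal of }\mathbb Z/q\mathbb Z\text{ generated by }\{Q(y):y\in\mathcal Y_0\}.\tag{4.6}$$

The group $SL_m(\mathbb Z/q_0\mathbb Z)$, where $q_0=\gcd(q,Q_0^2)$, has bounded order. So some pair $y_1$ of words of bounded length in $S$ is congruent to $y_0$ modulo $q_0$. For this pair,
$$Q(y_1)=Q_0(1+Q_0b)\quad\text{for some }b\in\mathbb Z/q\mathbb Z.\tag{4.7}$$
Put $\mathcal Y=\mathcal Y_0\cup\{y_1\}$. It consists of boundedly many pairs of words of bounded length.

*Step 2: descent.* Fix $y\in\mathcal Y$. For $\xi\in\widehat M$, let $j(\xi)$ be the least integer $j\ge0$ such that
$$\max_{x\in B}\bigl\|\xi\bigl(P(y)^j\,x(y)\,v\bigr)\bigr\|>2^{-j}\eta,$$
and put $j(\xi)=\infty$ if there is none. Let
$$\Omega_0=\{\xi:j(\xi)=0\},\qquad\Omega=\{\xi:1\le j(\xi)<\infty\}.$$
Each $x\in B$ is a fixed integer combination of words. So (4.5) and Markov's inequality give $\nu(\Omega_0)=O(\varepsilon)$. We show that also $\nu(\Omega)=O(\varepsilon)$.

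Let $\xi\in\Omega$ and $j=j(\xi)$. Apply Proposition 3.3 with
$$\chi(x)=\xi\bigl(P(y)^{j-1}x(y)\,v\bigr),\qquad\delta=2^{-(j-1)}\eta .$$
Since $P(y)$ is a scalar, the conclusion is that
$$\omega\{g:\ j(\xi\circ g(y))<j(\xi)\}\ge3/4\qquad\text{for every }\xi\in\Omega.\tag{4.8}$$

Now choose $\xi$ with law $\nu$ and $g$ with law $\omega$ independently, and put $\xi'=\xi\circ g(y)$. The measure $\omega$ is symmetric and $\nu$ is almost invariant, so the laws of $(\xi,\xi')$ and $(\xi',\xi)$ differ by $O(\varepsilon)$. The two events
$$\{\xi,\xi'\in\Omega,\ j(\xi')<j(\xi)\},\qquad\{\xi,\xi'\in\Omega,\ j(\xi')>j(\xi)\}$$
are disjoint, are contained in $\{\xi\in\Omega\}$, and have the same probability up to $O(\varepsilon)$. So the first has probability at most $\frac12\nu(\Omega)+O(\varepsilon)$.

If $\xi\in\Omega$ and $j(\xi')<j(\xi)$, then either the first event occurs or $\xi'\in\Omega_0$. Hence (4.8) gives
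$$\tfrac34\nu(\Omega)\le\tfrac12\nu(\Omega)+\nu(\Omega_0)+O(\varepsilon),$$
and so $\nu(\Omega)=O(\varepsilon)$.

*Step 3: the remaining characters vanish at $v$.* Write $\theta=\xi(v)$. Recall that $z\cdot1\in B$. By Step 2 and the hypothesis, outside a set of measure $O(\varepsilon)$ we have
$$\|\theta\|\le\eta,\qquad\|P(y)^jz(y)\,\theta\|\le2^{-j}\eta\quad\text{for all }y\in\mathcal Y,\ j\ge0.\tag{4.9}$$
We claim that (4.9) implies $\theta=0$.

A sequence in $\mathbb R/\mathbb Z$ that tends to $0$, and in which each term is a fixed integer times the previous one, is eventually zero. This is because multiplication by a non-zero integer does not decrease $\|\cdot\|$ near $0$. So for each $y\in\mathcal Y$, some power of $Q(y)$ kills $\theta$. By (4.6), some power of $Q_0$ kills $\theta$.

Suppose that $\theta\ne0$, and let $\theta'$ be the last non-zero term of the sequence
$$\theta,\quad z(y_1)\theta,\quad P(y_1)z(y_1)\theta,\quad P(y_1)^2z(y_1)\theta,\ \dots$$
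Then $Q(y_1)\theta'=0$. A power of $Q_0$ kills $\theta'$, so $1+Q_0b$ acts invertibly on the group generated by $\theta'$. By (4.7), $Q_0\theta'=0$. Thus $\|\theta'\|\ge1/|Q_0|>\eta$, contradicting (4.9). This proves the claim.

We have shown that $\nu\{\xi:\xi(v)\ne0\}=O(\varepsilon)$. By almost invariance, the same holds with $wv$ in place of $v$, for every word $w$ of bounded length in $S$.

Finally, the $U_r$-submodule of $M_d(U_r)$ spanned by the images under $\rho$ of all words in $r$ letters is finitely generated. Evaluating at $S$, we see that $M_v$ is generated as an abelian group by boundedly many vectors $wv$ with $w$ of bounded length. A union bound completes the proof. $\square$

***Proof of Theorem 3.5:*** The space $\operatorname{Fix}(M_v)$ and its orthogonal complement are invariant under $S$ and $M$. So we may assume that $\psi$ is a unit vector orthogonal to $\operatorname{Fix}(M_v)$. Let $\varepsilon=\max_{t\in S\cup\{v\}}\|\pi(t)\psi-\psi\|$, and let $\nu$ be the spectral measure of $\psi$ for the abelian group $M$.

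Each $s\in S$ moves $\nu$ by at most $2\varepsilon$. Also
$$\int|e^{2\pi i\xi(v)}-1|^2\,d\nu\le\varepsilon^2,$$
which gives $\int\|\xi(v)\|\,d\nu\le\varepsilon$. The characters trivial on $M_v$ have $\nu$-measure zero. Theorem 3.4 therefore gives $1=O(\varepsilon)$, as required. $\square$

***Proof of Theorem 1.2:*** We prove the statement for the graph on $M$ defined by any $\rho$ and any $v$ with $M_v=M$. For the standard representation this condition holds whenever $v$ is unimodular, as one sees by applying elementary matrices to $v$.

Let $SL_m(\mathbb Z/q\mathbb Z)\ltimes M$ act on $\ell^2(M)$. The vectors fixed by $M$ are the constants. If $|Y|\le|M|/2$, the indicator of $Y$ has squared distance at least $|Y|/2$ from the constants. By Theorem 3.5, some $t\in S\cup\{v\}$ satisfies
$$|tY\setminus Y|\ge|Y|/(4C^2).$$
So balls grow by a fixed factor until they contain more than half of the vertices, and the diameter is $O(\log|M|)$. $\square$

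***Proof of Theorem 1.3:*** Let $V^+$ and $V^-$ be the groups of matrices of the second and third type in the statement, with $v$ and $w$ now ranging over all vectors. The group $SL_m(\mathbb Z/q\mathbb Z)$ acts on them through the standard representation and its dual.

Let $\psi$ be a unit vector moved by less than $\kappa$ by each generator. By Theorem 3.5, every element of $V^+\cup V^-$ moves $\psi$ by $O(\kappa)$. Every elementary matrix either lies in $V^+\cup V^-$ or is a commutator
$$e_{ij}(x)=[e_{i,m+1}(x),e_{m+1,j}(1)].$$

Carter and Keller [CK] proved that every element of $SL_{m+1}(\mathbb Z)$, for $m\ge2$, is a product of boundedly many elementary matrices. The same then holds in its quotients $SL_{m+1}(\mathbb Z/q\mathbb Z)$. Hence every group element moves $\psi$ by $O(\kappa)$. For small $\kappa$ this is at most $1/2$, and the vector of least norm in the closed convex hull of the orbit of $\psi$ is non-zero and fixed. $\square$

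***Proof of Theorem 1.4:*** Let $\Gamma_a$ be the kernel of $G_n\to G_a$. Fix $i$, and put $a=2^i$ and $b=\min(2a,n)$. The map $1+p^aX\mapsto X$ identifies $\Gamma_a/\Gamma_b$ with
$$M=\mathfrak{sl}_m(\mathbb Z/p^{\,b-a}\mathbb Z),$$
and conjugation becomes the adjoint action. The image $v$ of $u_i$ is non-zero modulo $p$. Since $p\nmid2m$, the module $\mathfrak{sl}_m(\mathbb F_p)$ is irreducible under $SL_m(\mathbb F_p)$. Nakayama's lemma gives $M_v=M$.

By the proof of Theorem 1.2, every $x\in M$ is obtained from $0$ by a word of length $O(\log|M|)$ in the elements of $S^{\pm1}$ and the translations $\pm v$. Replace the translations by $u_i^{\pm1}$, and multiply on the right by the inverse of the product of the letters from $S^{\pm1}$. The result is a product of conjugates of $u_i^{\pm1}$ that represents $x$ in $\Gamma_a/\Gamma_b$. Its length in $T$ is $O(\log|\Gamma_a/\Gamma_b|)$.

Given an element of $G_n$, first match it modulo $p$ and then correct it in each block in turn. The total length is at most $\operatorname{diam}(G_1,S)+O(\log|G_n|)$, with a constant depending on $m$ and $|S|$.

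To remove the dependence on $|S|$, let $n\ge2$ and choose a subset $S_0\subset S$ with at most $|G_2|$ elements and the same image in $G_2$. As $p$ is odd, the $p$-th power map sends $\Gamma_j/\Gamma_{j+1}$ onto $\Gamma_{j+1}/\Gamma_{j+2}$ for $1\le j\le n-2$. So $S_0$ generates $G_n$, and we may use it in place of $S$ in each block.

For the Laplacian, it is enough to show that in each non-trivial irreducible representation $\pi$, every unit vector is moved by at least $c(m,p)>0$ by some element of $T$. This is clear if $\pi$ factors through the fixed finite group $G_1$. Otherwise there is a block for which $\pi$ is trivial on $\Gamma_b$ and non-trivial on $\Gamma_a$. By irreducibility, the normal subgroup $\Gamma_a$ fixes no non-zero vector. The claim now follows from Theorem 3.5, applied to $H=G_n/\Gamma_b$ with the set $S_0$ and the element $u_i$. $\square$

**Remark 4.1.** The bound on $|S|$ cannot be dropped from Theorem 3.5. Let $q$ be a product of distinct primes $p_1,\dots,p_k$, and let $S$ be a union of generating sets of the factors $SL_m(\mathbb Z/p_i\mathbb Z)$. Take the standard representation and a unimodular $v$. For each $i$, choose a character $\xi_i$ of order $p_i$ that is trivial on $v$. The function $\sum_ie^{2\pi\sqrt{-1}\,\xi_i}$ is orthogonal to the constants in $\ell^2(M)$, and each generator moves it by at most $2/\sqrt k$ times its norm.
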